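# Non-vanishing of Dirichlet theta values: a proof of Louboutin's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta(1,\chi)$ be the value of the theta function of a primitive Dirichlet character $\chi$ at its point of symmetry. We prove Louboutin's conjecture that $\theta(1,\chi)\ne0$ for every character of prime conductor. The best previous result, announced by Harper, gives a positive proportion of characters. For composite conductors, Cohen and Zagier found characters with $\theta(1,\chi)=0$. We prove that there are only finitely many.

## 1. Introduction

For a character $\chi$ modulo $N$ with $\chi(-1)=(-1)^\kappa$, $\kappa\in\{0,1\}$, put
$$\theta(1,\chi)=\sum_{n\ge1}n^\kappa\chi(n)e^{-\pi n^2/N}.$$
If $\chi$ is primitive and $\theta(1,\chi)\ne0$, the root number of $L(s,\chi)$ equals $\theta(1,\chi)/\overline{\theta(1,\chi)}$. Louboutin [L2] conjectured that $\theta(1,\chi)\neq0$ for every non-trivial character modulo a prime $p$. The following results were known.

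* Louboutin [L1] obtained non-vanishing for $\gg p/\log p$ odd characters, and Louboutin and Munsch [LM] did the same for even characters.
* La Bretèche, Munsch and Tenenbaum [BMT] obtained $p/(\log p)^{\delta+o(1)}$ even characters, where $\delta=0.086\ldots$.
* Harper [H1] showed that theta values typically have better than square-root cancellation, and observed that matching lower bounds for their low moments would give a positive proportion of non-vanishing. He announces that result in [H2].
* Bengoechea [Be] and Guo and Peng [GP] used Galois theory to treat almost all characters for certain sparse sets of primes.
* Cohen and Zagier [CZ] examined all primitive characters of conductor at most $52100$. Exactly two conjugate pairs, of conductors $300$ and $600$, have $\theta(1,\chi)=0$.

We prove the conjecture, together with an exact valuation formula.

**Theorem 1.** *Let $p$ be an odd prime. Then $\theta(1,\chi)\ne0$ for every character $\chi$ modulo $p$.*

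*More precisely, let $\nu$ be a valuation of $\overline{\mathbb Q}\subset\mathbb C$ with $\nu(p)=1$, and let $\omega$ be the corresponding Teichmüller character. If $1\le a,b\le p-1$ have the same parity, then $\theta(1,\omega^a)/\theta(1,\omega^b)$ is algebraic, and*
$$\nu\left(\frac{\theta(1,\omega^a)}{\theta(1,\omega^b)}\right)=\frac{b-a}{2(p-1)}.$$

The case $a+b=p-1$ of the formula is Stickelberger's valuation of the Gauss sum.

**Theorem 2.** *There is an effectively computable $N_*$ such that $\theta(1,\chi)\ne0$ for every primitive character of conductor greater than $N_*$.*

The examples of Cohen and Zagier show that some exceptions must be allowed. We do not compute $N_*$, and we do not prove that their examples are the only ones.

### Method

A theta value is a linear form on the Weil representation, evaluated at $\chi$. Modulo a prime above $p$, the even and odd parts of this representation become spaces of binary forms, and the characters become the monomials. We determine the reduction of the linear form closely enough to see that it kills no monomial. This proves Theorem 1.

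For Theorem 2, Shimura reciprocity shows that a single zero forces the linear form to vanish on the orbit of $\chi$ under a norm-one torus. We show that the span of this orbit nearly contains a large, simply described subspace. An equidistribution estimate then gives a contradiction.

Reciprocity was applied to these values in [Be]. Combining Galois conjugacy with an average goes back to Rohrlich [Ro], and averaging over norm-one tori in the Weil representation is used by Kurlberg and Rudnick [KR]. Integral models of the Weil representation are known (see [CP]), as is the fact that its constituents reduce to symmetric powers. We prove the explicit version that we need.

### Notation

Write $e(x)=e^{2\pi ix}$. Let $V_N$ be the space of complex functions on $\mathbb Z/N\mathbb Z$, with its standard inner product, and let $\delta_b$ be the indicator function of $b$. Define unitary operators
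$$Mf(x)=e(x^2/N)f(x),\qquad \mathcal Ff(x)=N^{-1/2}\sum_y e(xy/N)f(y),\qquad S=i^{-\kappa}\mathcal F.$$
Let $\vartheta(\tau)=\sum_{n\in\mathbb Z}e^{\pi in^2\tau}$, which has no zeros in the upper half-plane $\mathbb H$. If $f$ has parity $\kappa$, meaning that $f(-x)=(-1)^\kappa f(x)$, put
$$F_f(\tau)=\vartheta(\tau)^{-1-2\kappa}\sum_{n\in\mathbb Z}n^\kappa f(n)e^{\pi in^2\tau/N}.$$
This is a modular function for a congruence subgroup [S2, §2], holomorphic on $\mathbb H$. We have $F_\chi(i)=2\theta(1,\chi)/\vartheta(i)^{1+2\kappa}$. The definition and Poisson summation give
$$F_f(\tau+2)=F_{Mf}(\tau),\qquad F_f(-1/\tau)=F_{Sf}(\tau).\tag{1.1}$$
The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ generate the group $\Gamma_\theta$ of matrices in $SL_2(\mathbb Z)$ that are diagonal or antidiagonal modulo $2$.

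## 2. The Weil representation modulo $p$

Let $N=p$ be an odd prime and $h=(p-1)/2$. In this section $\zeta$ is any primitive $p$th root of unity, and $M,\mathcal F$ are defined using $\zeta^x$ in place of $e(x/p)$.

Let $\mathcal G$ be the group generated by $M$, $\mathcal F$ and the scalar $i$. Each of its elements has one of the forms
$$\text{(I)}\quad f\mapsto c\,\zeta^{ax^2}f(bx),\qquad\qquad \text{(II)}\quad f\mapsto c\,p^{-1/2}\sum_y\zeta^{ax^2+bxy+dy^2}f(y),$$
with $c^4=1$ and $b\in\mathbb F_p^\times$. Indeed, completing the square shows that this finite set of operators is stable under left multiplication by the generators. In particular, $\mathcal G$ is finite.

Let $\mathcal O\subset\overline{\mathbb Q}$ be the valuation ring of $\nu$, with maximal ideal $\mathfrak m$ and residue field $\mathbf k$. Put $\varpi=\zeta-1$, so that $\varpi^{p-1}\equiv-p\pmod{\varpi^p}$. We have $\omega(x)\equiv x\pmod p$ and $\omega(0)=0$. By $\omega^0$ we mean the constant function $\mathbf 1$. Stickelberger's congruence [La, Ch. 1, §2] states that
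$$\sum_{x\ne0}\omega(x)^{-l}\zeta^x\equiv-\varpi^l/l!\pmod{\varpi^{l+1}}\qquad(1\le l\le p-2).\tag{2.1}$$
Expanding in multiplicative characters therefore gives
$$\zeta^x=\sum_{l=0}^{p-1}c_l\,\omega^l(x),\qquad c_l\equiv\varpi^l/l!\pmod{\varpi^{l+1}}.\tag{2.2}$$
Here the extreme coefficients are $c_0=1$ and $c_{p-1}=-p/(p-1)$.

Fix $\kappa$ and put $m=h-\kappa$. The functions
$$u_j=\varpi^j\omega^{2j+\kappa}\qquad(0\le j\le m)$$
form a basis of the functions of parity $\kappa$. Let $\Lambda$ be their $\mathcal O$-span. Identify $\Lambda/\varpi\Lambda$ with the binary forms of degree $m$ over $\mathcal O/\varpi\mathcal O$ by the linear map $f\mapsto P_f$, where
$$P_{u_j}=\frac{2^jm!}{(m-j)!}X^{m-j}Y^j.$$

**Lemma 2.1.** *The lattice $\Lambda$ is stable under $\mathcal G$. There is a unit $\rho$ such that, for all $f\in\Lambda$,*
$$P_{Mf}(X,Y)=P_f(X+2Y,Y),\qquad P_{\mathcal Ff}(X,Y)=\rho P_f(Y,-X).$$

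*Proof.* By (2.2), $Mu_j=\sum_lc_l\varpi^j\omega^{2(j+l)+\kappa}$. If $j+l>m$, then $\omega^{2(j+l)+\kappa}=\omega^{2n+\kappa}$ for some $n\le m$, so that term lies in $\varpi\Lambda$. Hence
$$Mu_j\equiv\sum_{l\le m-j}u_{j+l}/l!\pmod{\varpi\Lambda},$$
which is the first formula.

Put $n=m-j$, and let $\rho_0$ be the unit $-\varpi^h/\sqrt p$. We claim that
$$\mathcal Fu_j\equiv\rho_0\,u_n/(2n+\kappa)!\pmod{\varpi\Lambda}.$$
For $0<2j+\kappa<p-1$, this follows from (2.1). In the two remaining cases $\kappa=0$, and it follows from
$$\mathcal Fu_0=\sqrt p\,(u_0-\varpi^{-m}u_m),\qquad \mathcal Fu_m=\rho_0u_0+\sqrt p\,(\varpi^mu_0-u_m).$$
Since $m\equiv-\frac12-\kappa\pmod p$, we have $(2n+\kappa)!\equiv(-4)^nn!\,m!/j!\pmod p$. Thus
$$P_{\mathcal Fu_j}=\frac{\rho_0}{(-2)^nn!}X^jY^n.$$
This is the second formula, with $\rho=\rho_0/((-2)^mm!)$. ∎

In particular, each element of $\mathcal G$ acts on forms as a unit times an invertible linear substitution.

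## 3. Proof of Theorem 1

Take $\zeta=e(1/p)$. Write $q=e^{\pi i\tau}$ and $D=q\,d/dq$. Let $\lambda\in16q(1+q\mathbb Z[[q]])$ be the modular lambda function, so that $\lambda(i)=1/2$. Put
$$A=\prod_{n\ge1}(1-q^{2n}),\qquad C=\prod_{n\ge1}(1+q^{2n-1}),\qquad \Delta=\lambda(1-\lambda)/16.$$
We use Jacobi's triple product and the classical identities [BB, Chs. 2–3]
$$\vartheta=AC^2,\qquad \Delta=qC^{-24},\qquad \vartheta^2=\sum_{j\ge0}\binom{2j}{j}^2\Big(\frac\lambda{16}\Big)^j,\qquad D\lambda=\lambda(1-\lambda)\vartheta^4.\tag{3.1}$$

**Lemma 3.1.** *Let $(G_s)$ be a finite family of modular functions, holomorphic on $\mathbb H$, with expansions in $\mathcal O[[q^{1/p}]]$. Suppose that $\tau\mapsto\tau+2$ and $\tau\mapsto-1/\tau$ permute the family. Then $\prod_s(T-G_s)$ has coefficients in $\mathcal O[\lambda]$. In particular, every $G_s(i)$ lies in $\mathcal O$.*

*Proof.* The coefficients are invariant under $\Gamma_\theta\supset\Gamma(2)$. They are holomorphic at $\infty$, and hence at $0$. They are therefore polynomials in $\lambda$. These polynomials have coefficients in $\mathcal O$ because $\mathcal O[[q]]=\mathcal O[[\lambda]]$. Finally, $\lambda(i)\in\mathcal O$. ∎

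For the same reason, two elements of $\mathcal O[\lambda]$ with congruent $q$-expansions have congruent values at $i$.

### 3.1. The reduced linear form

Applying Lemma 3.1 to $(F_{gf})_{g\in\mathcal G}$ shows that $F_f(i)\in\mathcal O$ for $f\in\Lambda$. Put
$$\mu=\min_{f\in\Lambda}\nu(F_f(i)).$$
We shall see in each case that $\mu<\infty$. Dividing $f\mapsto F_f(i)$ by a number of valuation $\mu$ and reducing modulo $\mathfrak m$ then gives a non-zero linear form $\ell$ on the binary forms of degree $m$ over $\mathbf k$. Put $b_j=\ell(X^{m-j}Y^j)$.

Theorem 1 follows once we show that every $b_j$ is non-zero, since then
$$\nu(F_{\omega^{2j+\kappa}}(i))=\mu-j/(p-1).$$

By (1.1), $F_{Sf}(i)=F_f(i)$. Lemma 2.1 therefore gives
$$b_j=0\iff b_{m-j}=0.\tag{3.2}$$

**Lemma 3.2.** *If $\mu<1/(2(p-1))$, then every $b_j$ is non-zero.*

*Proof.* Let $f_j=\frac{(m-j)!}{2^jm!}u_j$, so that $P_{f_j}=X^{m-j}Y^j$. Suppose that $j+l=j'+l'$. By Lemma 2.1, $P_{gf_j}P_{gf_l}=P_{gf_{j'}}P_{gf_{l'}}$ for every $g\in\mathcal G$. Also, for $f\in\Lambda$, the definition of the $u_j$ gives the congruence of expansions
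$$F_f\equiv P_f(1,0)F_{u_0}\pmod\varpi.$$
Lemma 3.1 therefore applies to the family
$$\varpi^{-1}\big(F_{gf_j}F_{gf_l}-F_{gf_{j'}}F_{gf_{l'}}\big),\qquad g\in\mathcal G.$$
Since $2\mu<\nu(\varpi)$, we obtain $b_jb_l=b_{j'}b_{l'}$.

Let $j$ be least with $b_j\ne0$. By (3.2), $j\le m/2$. If $j>0$, then $b_j^2=b_{j-1}b_{j+1}=0$, a contradiction. Hence $b_0$ and $b_m$ are non-zero, and $b_lb_{m-l}=b_0b_m\ne0$ for all $l$. ∎

### 3.2. Even characters

The product $\prod_{a\bmod p}(1\pm\zeta^{an}q^{n/p})$ equals $1\pm q^n$ if $p\nmid n$, and $(1\pm q^{n/p})^p$ otherwise. Thus $\vartheta=AC^2$ gives
$$\vartheta(p\tau)\prod_{a\bmod p}\vartheta\Big(\frac{\tau+2a}p\Big)=\vartheta(\tau)^{p+1}.$$
The $p+1$ functions $M^a\mathbf 1$ and $\mathcal F\mathbf 1=\sqrt p\,\delta_0$ lie in $\Lambda$. By this identity, the product of the corresponding values $F_f(i)$ is $\sqrt p$. Hence $\mu\le1/(2(p+1))$, and Lemma 3.2 applies.

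### 3.3. Derivatives of $\vartheta$ modulo $p$

For the rest of §3, $\kappa=1$. If $p=3$ or $5$, the first term of $\theta(1,\chi)$ exceeds the sum of the absolute values of the others. Then $\mu<\infty$ and $m\le1$, so (3.2) suffices. Assume now that $p\ge7$.

Lucas's theorem and (3.1) give
$$\vartheta^2\equiv H(\lambda)\vartheta^{2p}\pmod p,\qquad H(\lambda)=\sum_{j=0}^h\binom{2j}j^2\Big(\frac{\lambda}{16}\Big)^j.$$
Differentiating twice gives
$$D\vartheta\equiv H_1(\lambda)\vartheta^{2p+3},\qquad D^2\vartheta\equiv H_2(\lambda)\vartheta^{4p+5}\pmod p,\tag{3.3}$$
where
$$H_1=\tfrac12\lambda(1-\lambda)H',\qquad H_2=\lambda(1-\lambda)H_1'H+3H_1^2.$$

Since $h\equiv-\frac12\pmod p$, we have
$$H(\lambda)\equiv\sum_j\binom hj\binom{h+j}j(-\lambda)^j=\mathcal L_h(1-2\lambda),$$
where $\mathcal L_n$ is the Legendre polynomial. Recall that $\mathcal L_n(0)$ is $0$ for odd $n$ and $\pm2^{-n}\binom n{n/2}$ for even $n$. Also $\mathcal L_n'(0)=n\mathcal L_{n-1}(0)$ and $\mathcal L_n''(0)=-n(n+1)\mathcal L_n(0)$. Consequently, modulo $p$,
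$$\begin{aligned}&H_1(\tfrac12)\not\equiv0&&\text{if }p\equiv3\pmod 4,\\ &H_2(\tfrac12)\equiv H(\tfrac12)^2/32\not\equiv0&&\text{if }p\equiv1\pmod 4.\end{aligned}\tag{3.4}$$

### 3.4. Odd characters, $p\equiv3\pmod4$

For $1\le b\le h$, put
$$s_b(x)=(\zeta^{bx}-\zeta^{-bx})/\varpi,\qquad t_b=-\mathcal Fs_b=\sqrt p\,(\delta_b-\delta_{-b})/\varpi.$$
These lie in $\Lambda$, by (2.2) and Lemma 2.1. Completing the square shows that $M$ and $S$ permute the $h(p+1)$ functions $M^as_b$, $t_b$, up to $4p$th roots of unity. Define
$$\Phi=\prod_{b=1}^h\Big(F_{\delta_b-\delta_{-b}}\prod_{a\bmod p}F_{M^as_b}\Big).$$
Then $\Phi^{4p}\in\mathcal O[\lambda]$ by Lemma 3.1.

We compute the expansion of $\Phi$ modulo $\mathfrak m$. The numerator of $F_{M^as_b}$ is congruent to $2b\sum_nn^2q^{n^2/p}$. The product of these numerators over $a$ is therefore congruent to $2b\,D\vartheta$. The numerator of $F_{\delta_b-\delta_{-b}}$ is congruent to $2b\sum_{n\equiv b\,(p)}q^{n^2/p}$. By the triple product,
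$$\begin{aligned}\prod_{b=1}^h\sum_{n\equiv b\,(p)}q^{n^2/p}&=q^{(p^2-1)/24}\prod_{n\ge1}(1-q^{2pn})^h\prod_{\substack{n\ge1\text{ odd}\\p\nmid n}}(1+q^n)\\ &\equiv q^{(p^2-1)/24}A^{ph}C^{1-p}=\Delta^{(p^2-1)/24}\vartheta^{ph}.\end{aligned}$$
The denominators contribute $\vartheta^{-3h(p+1)}$. Thus (3.3) gives, for a unit $c$,
$$\Phi\equiv c\,\Delta^{(p^2-1)/24}H_1(\lambda)^h.$$
By (3.4), $\Phi(i)$ is a unit.

The valuations of $F_f(i)$, over our $h(p+1)$ elements of $\Lambda$, therefore sum to $h\,\nu(\sqrt p/\varpi)<h/2$. So $\mu<1/(2(p+1))$, and Lemma 3.2 applies.

### 3.5. Odd characters, $p\equiv1\pmod4$

Now $m=(p-3)/2$ is odd and at least $5$. For an odd $\mathcal O$-valued function $f$ and $g\in\mathcal G$, put
$$G_{g,f}=F_{gf}/F_{g\delta_0}^2,$$
where the denominator is formed with parity $0$.

If $g$ has type (I), then $g\delta_0=c\delta_0$ and $gf$ is $\mathcal O$-valued. If $g$ has type (II), then $g\delta_0=cp^{-1/2}M^a\mathbf 1$ and $\sqrt p\,gf$ is $\mathcal O$-valued. The functions $F_{\delta_0}$ and $F_{M^a\mathbf 1}$ have no zeros in $\mathbb H$, and have integral expansions with constant term $1$. Hence every $G_{g,f}$ is holomorphic with integral expansion, and this expansion vanishes modulo $\mathfrak m$ in type (II).

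By (1.1), Lemma 3.1 applies to $(G_{g,f}^4)_{g\in\mathcal G}$. Therefore
$$G_{g,f}(i)\in\mathcal O.\tag{3.5}$$

Take $f=\omega^3$. For $g$ of type (I), we have modulo $\mathfrak m$
$$G_{g,\omega^3}^p\equiv c'\,(D^2\vartheta)\,\vartheta^{-3p}H^p\equiv c'H_2H^p\vartheta^{p+5},\qquad (c')^{p-1}=1.$$
Consequently
$$G_{g,\omega^3}^{p(p-1)}\equiv J(\lambda),\qquad J=H_2^{p-1}H^{p(p-1)-(p+5)/2}.$$
By Lemma 3.1, the polynomial $\prod_g\big(T-G_{g,\omega^3}(i)^{p(p-1)}\big)$ reduces to $(T-J(\frac12))^{n_1}T^{n_2}$, where $n_1,n_2$ count the elements of the two types. Since $J(\frac12)\not\equiv0$ by (3.4), some $G_{g,\omega^3}(i)$ is a unit.

Fix such a $g$. Then $F_{g\omega^3}(i)\ne0$, so $\mu<\infty$. Taking $f=\omega^{2j+1}$ in (3.5), we obtain
$$\nu(F_{gu_j}(i))>\nu(F_{gu_1}(i))\ge\mu\qquad(2\le j\le m).$$
The forms $P_{u_j}$ with $j\ge2$ span the multiples of $Y^2$. Hence, by Lemma 2.1, $\ell$ kills all multiples of $(\alpha X+\beta Y)^2$ for some $(\alpha,\beta)\ne(0,0)$. That is,
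$$\alpha^2b_j+2\alpha\beta b_{j+1}+\beta^2b_{j+2}=0\qquad(0\le j\le m-2).$$
If $\alpha\beta=0$, this and (3.2) force $\ell=0$, which is impossible. Thus
$$b_j=(d_0+d_1j)(-\alpha/\beta)^j,\qquad(d_0,d_1)\ne(0,0).$$
Since $m<p$, at most one $b_j$ vanishes. Since $m$ is odd, (3.2) says that zeros occur in pairs. So none vanishes, and Theorem 1 is proved. ∎

## 4. Reciprocity and equidistribution

From now on, $\chi$ is primitive of large conductor $N$ and parity $\kappa$. All implied constants are effective. A product of one absolute constant for each prime dividing $N$ is $O_\varepsilon(N^\varepsilon)$, and we use this without comment.

Put
$$\phi(y)=(y/\sqrt N)^\kappa e^{-\pi y^2/N},\qquad v_0(x)=\sum_{n\equiv x\,(N)}\phi(n),\qquad v=v_0/\|v_0\|.$$
For $f$ of parity $\kappa$, the value $F_f(i)$ is a fixed non-zero multiple of $\langle f,v\rangle$. Since $v$ is real and the matrix of $S$ is symmetric, (1.1) gives $Sv=v$.

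Identify $z=(a,b)$ with $a+bi$, and define
$$\pi(z)f(x)=e\Big(\frac{b(2x-a)}{2N}\Big)f(x-a).$$
This depends only on $z$ modulo $2N$, so it is defined for $z\in\widehat{\mathbb Z}[i]$. Up to sign, it depends only on $z$ modulo $N$. Representatives modulo $N$ give an orthonormal basis of $\operatorname{End}V_N$ for the inner product $N^{-1}\operatorname{tr}(B_1B_2^*)$. Direct calculation gives
$$\begin{gathered}\pi(z)\pi(z')=e\Big(\frac{ba'-ab'}{2N}\Big)\pi(z+z'),\\ M\pi(a,b)M^{-1}=\pi(a,b+2a),\qquad \mathcal F\pi(z)\mathcal F^{-1}=\pi(iz).\end{gathered}\tag{4.1}$$

By (1.1) and (4.1), each $\gamma\in\Gamma_\theta$ has a unitary operator $U_\gamma$, a word in $M$ and $S$, such that
$$F_f(\gamma\tau)=F_{U_\gamma f}(\tau),\qquad U_\gamma\pi(z)U_\gamma^{-1}=\pi(z\gamma).$$
The second identity determines $U_\gamma$, up to a scalar, from $\gamma$ modulo $2N$.

Write $\mathbb Z_p[i]=\mathbb Z_p\otimes\mathbb Z[i]$, and put
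$$\mathbb T_p=\{t\in\mathbb Z_p[i]:t\bar t=1\},\qquad \mathbb T=\prod_p\mathbb T_p,\qquad [\alpha+\beta i]=\begin{pmatrix}\alpha&\beta\\-\beta&\alpha\end{pmatrix}.$$
For $t\in\mathbb T$, any lift of $[t]\bmod 2N$ to $SL_2(\mathbb Z)$ lies in $\Gamma_\theta$. We obtain unitary operators $U_t$, defined and multiplicative up to scalars, with
$$U_t\pi(z)U_t^{-1}=\pi(tz).$$

We use Shimura's reciprocity law [S1, Theorem 6.31] in the following form. The group $GL_2(\mathbb Z/n\mathbb Z)$ acts on the modular functions of level $n$ with Fourier coefficients in $\mathbb Q(e(1/n))$. Matrices of determinant one act by substitution, and $\operatorname{diag}(1,d)$ acts on coefficients by $e(1/n)\mapsto e(d/n)$. *If such a function $F$ is finite at $i$ and $s\in\widehat{\mathbb Z}[i]^\times$, then $F^{[s]}(i)$ is a Galois conjugate of $F(i)$.*

**Lemma 4.1.** *Suppose that $\theta(1,\chi)=0$. Then:*

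(a) *$\langle U_t\chi,v\rangle=0$ for every $t\in\mathbb T$;*

(b) *$\theta(1,\chi^{a^2})=0$ for every $a$ prime to the order of $\chi$.*

*Proof.* Apply reciprocity to $F_\chi$, with a level $n$ divisible by $2N$ and by the order of $\chi$. Taking $s=t$ gives (a).

For (b), we may assume that $(a,n)=1$. Take $s\equiv a\pmod n$. Then $[s]\equiv\operatorname{diag}(1,a^2)\gamma$, where $\gamma\in\Gamma(2)$ and $\gamma\equiv\operatorname{diag}(a,a^{-1})\pmod n$. Hence $F_{\chi^{a^2}}(\gamma i)=0$. The dilation $f(x)\mapsto f(a^{-1}x)$ conjugates the $\pi(z)$ in the same way as $U_\gamma$, so the two operators are proportional. Every character is an eigenvector of this dilation, which proves (b). ∎

Call $z\in\mathbb Z_p[i]$ *primitive* if $p\nmid z$. We need the bound
$$\text{a primitive $z$ has at least $p^j/8$ images modulo $p^j$ under $\mathbb T_p$.}\tag{4.2}$$
For odd $p$, the group $\mathbb T_p$ is procyclic. Its image modulo $p^j$ has order $p^j(1\pm1/p)$ and acts freely on primitive vectors. For $p=2$, a primitive $z$ divides $2$, so $tz\bmod 2^j$ determines $t\bmod 2^{j-1}$. Moreover, every element of $4\mathbb Z_2$ is the imaginary part of some $t\in\mathbb T_2$. This proves (4.2).

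For $B\in\operatorname{End}V_N$, put
$$\widehat B(z)=\frac{\operatorname{tr}(B\pi(z)^*)}N,\qquad \|B\|_*^2=\sum_{z=(a,b)\bmod N}\frac{|\widehat B(z)|^2}{\gcd(a,b,N)}.$$
Note that $\|B\|_*^2\le N^{-1}\operatorname{tr}(BB^*)$.

**Lemma 4.2.** *If $B$ commutes with every $U_t$, then*
$$\langle Bv,v\rangle=N^{-1}\operatorname{tr}B+O_\varepsilon(N^\varepsilon\|B\|_*).$$

*Proof.* We have $\|v_0\|^2\gg\sqrt N$. By Poisson summation,
$$|\langle\pi(z)v_0,v_0\rangle|\le\sum_{(a',b')\equiv z\,(N)}\left|\int_{\mathbb R}\phi(y)\phi(y-a')e(b'y/N)\,dy\right|.$$
With $z'=(a',b')$, the Gaussian integral is $\ll\sqrt N(1+|z'|^2/N)e^{-\pi|z'|^2/(2N)}$. Expanding $B=\sum_z\widehat B(z)\pi(z)$, we find that the error in the lemma is
$$\ll\sum_{z\in\mathbb Z^2\setminus N\mathbb Z^2}|\widehat B(z)|e^{-|z|^2/N}.$$

Fix $g\mid N$ with $g<N$, and consider the terms with $\gcd(a,b,N)=g$. Divide their classes modulo $N$ into $\mathbb T$-orbits $\Omega$. On each orbit, $|\widehat B|$ has a constant value $b_\Omega$. By (4.2), $|\Omega|\gg N^{1-\varepsilon}/g$. Therefore
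$$\sum_\Omega b_\Omega^2\ll N^{\varepsilon-1}g^2\|B\|_*^2.$$

Let $w_\Omega$ be the sum of $e^{-|z|^2/N}$ over the integer vectors whose class lies in $\Omega$. For these vectors, $|z/g|^2$ lies in one residue class modulo $N/g$. A positive integer $n$ has $O(n^\varepsilon)$ representations as a sum of two squares, so $w_\Omega\ll N^\varepsilon$. Also
$$\sum_\Omega w_\Omega\le\sum_{z\in\mathbb Z^2\setminus\{0\}}e^{-g^2|z|^2/N}\ll N/g^2.$$
Thus $\sum_\Omega w_\Omega^2\ll N^{1+\varepsilon}/g^2$. Apply the Cauchy–Schwarz inequality and sum over $g$. ∎

## 5. The span of a local orbit

Let $Q=p^k$ run over the prime powers exactly dividing $N$. Primitivity of $\chi$ implies that $Q\ne2$. The Chinese remainder theorem gives
$$V_N=\bigotimes V_Q,\qquad \chi=\bigotimes\chi_Q,\qquad M=\bigotimes M_Q,\qquad \mathcal F=\bigotimes\mathcal F_Q.$$
The local operators use the primitive additive characters $\psi_Q$ modulo $Q$ defined by $e(x/N)=\prod\psi_Q(x)$.

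Regard $z\in\mathbb Z_p[i]$ as having component zero at all other primes. Then $\pi(z)$ acts only on $V_Q$, as a scalar times $f\mapsto\psi_Q(bx)f(x-a)$. The scalar is $1$ if $ab\in2Q\mathbb Z_p$. These operators define $\|\cdot\|_*$ on $\operatorname{End}V_Q$, and this norm is multiplicative on tensor products.

For $t\in\mathbb T_p$, the operator $U_t$ commutes with the $\pi(z)$ at other primes, so it too acts only on $V_Q$. For $t=i\in\mathbb T_p$, it is proportional to $\mathcal F_Q$. Thus $U_t\mathcal F_QU_t^{-1}$ is a multiple of $\mathcal F_Q$ for all $t\in\mathbb T_p$. The trace of $\mathcal F_Q$ is a normalised quadratic Gauss sum, non-zero because $Q\ne2$. Hence $\mathcal F_Q$ commutes with every $U_t$.

We have $S^2\chi=\chi$ and $\chi+S\chi\ne0$. Indeed, $S\chi$ is the root number times $\bar\chi$, and the root number of a real primitive character is $1$. So $\chi$ has a non-zero component fixed by $S$. We may therefore choose a non-zero $\mathcal F_Q$-eigencomponent $f_Q$ of each $\chi_Q$ so that $S$ fixes $\bigotimes f_Q$. Let $S_Q$ be the multiple of $\mathcal F_Q$ that fixes $f_Q$. Then
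$$S=\bigotimes S_Q,\qquad S_Q^4=1,\qquad f_Q=\tfrac12(\chi_Q+S_Q\chi_Q).$$

Define
$$W_Q=\operatorname{span}\{U_tf_Q:t\in\mathbb T_p\}.$$
A superscript $+$ will denote the $S_Q$-fixed part of a space, so $W_Q\subset V_Q^+$. Lemma 4.1(a) gives
$$\theta(1,\chi)=0\quad\Longrightarrow\quad v\perp\bigotimes W_Q.\tag{5.1}$$

**Proposition 5.1.** (a) *For every $p$, $\dim W_Q\gg_pQ$.*

(b) *There is an absolute integer $p_0\ge5$ with the following property. If $p\ge p_0$, there is an orthogonal projection $B_Q$ on $V_Q$, commuting with every $U_t$, such that*
$$E_Q=\tfrac14B_Q(1+S_Q+S_Q^2+S_Q^3)$$
*is the orthogonal projection onto a subspace of $W_Q$ of dimension at least $Q/20$. With absolute implied constants,*
$$\|B_Q\|_*\ll Q^{-1/8},\qquad \operatorname{tr}(B_QS_Q^j)\ll Q^{3/4}\quad(j=1,2,3).$$

For (b), it suffices to find a subspace $V'$ stable under all $U_t$, with orthogonal projection $\Pi$, such that
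$$\begin{gathered}\dim V'\ge(\tfrac14-O(1/p))Q,\qquad\|\Pi\|_*\le Q^{-1/4},\\ |\operatorname{tr}(\Pi S_Q^j)|\le1\quad(j=1,2,3),\end{gathered}\tag{5.2}$$
and
$$\dim V'^+-\dim(W_Q\cap V')\ll Q^{3/4}.\tag{5.3}$$
Indeed, let $Z$ project orthogonally onto the orthogonal complement of $W_Q\cap V'$ in $V'^+$, and take $B_Q=\Pi-Z$. Since $Z$ has rank $O(Q^{3/4})$, the norm and trace bounds follow. Also $E_Q$ projects onto $W_Q\cap V'$, whose dimension is $\frac14\dim V'+O(Q^{3/4})$.

### 5.1. Part (b) when $Q=p$

Take $V'=V_p$. Then (5.2) holds and $\dim V_p^+=p/4+O(1)$. Let $\widetilde W$ be the span of the $U_t\chi_p$, so that $W_p=\widetilde W^+$.

Use §2 with $\zeta=\psi_p(1)$ and the parity of $\chi_p$. Then $\chi_p$ is proportional to some $u_j$. Let $t$ generate $\mathbb T_p$ modulo $p$. The two matrices generating $\Gamma_\theta$ also generate $SL_2(\mathbb F_p)$, so $U_t$ is proportional to some $g\in\mathcal G$. Comparing Lemma 2.1 with (4.1), the substitution attached to $g$ acts on $aX+bY$ by $(a,b)\mapsto(a,b)[t]$.

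Its eigenforms are $L_\pm=X\pm\iota Y$, where $\iota^2=-1$ in $\mathbf k$. The eigenvalues are mutually inverse, of order $p\pm1$. Hence the forms $L_+^{m-l}L_-^l$, for $0\le l<m$, have distinct eigenvalues. The coefficients of $X^{m-j}Y^j$ in this eigenbasis are proportional to the numbers $K_l\in\mathbb F_p$ defined by
$$K(x)=\sum_lK_lx^l=(1+x)^{m-j}(1-x)^j.$$
Vectors of $\Lambda$ that are independent modulo $\mathfrak m$ are independent over $\mathbb C$. Therefore
$$\dim\widetilde W\ge\#\{0\le l<m:K_l\ne0\}.$$

If $m=2j$, then $\chi_p$ is quadratic. It is an eigenvector of $\mathcal F_p$, so $W_p=\widetilde W$. Here $K=(1-x^2)^{m/2}$. Thus $\dim W_p\ge m/2=p/4+O(1)$, which gives (5.3).

Otherwise $s=m-2j$ is non-zero modulo $p$. From $(1-x^2)K'=(s-mx)K$, the numbers $y_l=l!K_l$ satisfy
$$y_{l+1}=sy_l+l(l-1-m)y_{l-1}.$$
Since $y_0=1$, backward recursion shows that no two consecutive terms among $y_0,\dots,y_m$ vanish. If $y_l=0$, then $y_{l+n}=A_n(l)y_{l+1}$, where
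$$A_0=0,\qquad A_1=1,\qquad A_{n+1}(x)=sA_n(x)+(x+n)(x+n-1-m)A_{n-1}(x).$$
By induction, $A_{2a+1}$ has leading term $x^{2a}$ and $A_{2a+2}$ has leading term $(a+1)s\,x^{2a}$, for indices below $p$. Hence $A_n$ has fewer than $n$ roots when $1\le n<p$.

So a gap of length $n$ between successive zeros of $(y_l)$ occurs fewer than $n$ times. There are at most $p^{2/3}$ gaps longer than $p^{1/3}$. The total number of zeros is therefore $O(p^{2/3})$.

It follows that $\widetilde W$ has codimension $O(p^{2/3})$ among the functions with the parity of $\chi_p$. That space contains $V_p^+$, so (5.3) holds.

### 5.2. Higher prime powers, and part (a)

Let $k\ge2$. Put $r=p^{\lfloor k/2\rfloor}$ for odd $p$, and $r=2^{\lfloor k/2\rfloor-1}$ for $p=2$. Let $R=Q/r$, so that $R^2\in2Q\mathbb Z_p$. We may assume $r>2$, since (a) is trivial for bounded $k$.

For $w=x+iy$ modulo $r$, let $V[w]$ consist of the functions $f\in V_Q$ supported on $n\equiv x\pmod r$ and satisfying $f(n+R)=\psi_Q(Ry)f(n)$. These spaces have dimension $Q/r^2$ and give an orthogonal decomposition of $V_Q$. They are the joint eigenspaces of the commuting operators $\pi(Rz)$:
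$$\pi(Ra,Rb)f=\psi_Q(R(bx-ay))f\qquad(f\in V[w]).\tag{5.4}$$
Since multiplication by $t\in\mathbb T_p$ preserves determinants, $U_tV[w]=V[tw]$.

By primitivity, there is a $p$-adic unit $c$ such that $\chi_Q(1+b)=\psi_Q(cb)$ for $b\in R\mathbb Z_p$. Thus the restriction of $\chi_Q$ to a unit class $x$ modulo $r$ lies in $V[x+ic/x]$. The operator $S_Q$ takes components with $xy\equiv c$ to components with $xy\equiv-c$. So the component $f_w$ of $f_Q$ in $V[w]$ is non-zero exactly when
$$xy\equiv\pm c\pmod r.\tag{5.5}$$

For $d$ modulo $r$, put
$$V(d)=\bigoplus_{w\bar w\equiv d}V[w],\qquad f^{(d)}=\sum_{w\bar w\equiv d}f_w.$$
Take $t=\sqrt{1-4R^2}+2Ri$, with real part congruent to $1$ modulo $2Q\mathbb Z_p$. By (4.1), $U_t$ is proportional to $M_Q^R\mathcal F_QM_Q^R\mathcal F_Q^{-1}$. This acts on $V[w]$ as $\psi_Q(R(x^2+y^2))$, so its eigenspaces are the $V(d)$. Consequently
$$W_Q=\bigoplus_dW(d),\qquad W(d)=\operatorname{span}\{U_tf^{(d)}:t\in\mathbb T_p\}\subset V(d).$$

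To prove (a), assume that $r\ge p^5$. Fourth powers of units take at least two values modulo $p^5$. Hence $\gg_pr$ units $x$ modulo $r$ satisfy $p^5\nmid x^4-c^2$.

For such an $x$, put $d=x^2+c^2/x^2$. If $x'+iy'$ satisfies (5.5) and has norm $d$, then
$$(x'^2-x^2)(x'^2-c^2/x^2)\equiv0\pmod r.$$
The two factors are not both divisible by $p^5$, so one is divisible by $r/p^4$. There are therefore $O_p(1)$ such points. We obtain $\gg_pr$ values of $d$ for which $f^{(d)}$ is non-zero and has $O_p(1)$ non-zero components.

For each such $d$, choose a basis of $W(d)$ from among the $U_tf^{(d)}$. The supports of these basis vectors cover a $\mathbb T_p$-orbit, which has at least $r/8$ points by (4.2). So $\dim W(d)\gg_pr$. Summing over $d$ gives $\dim W_Q\gg_pr^2\gg_pQ$.

### 5.3. Part (b) when $k\ge2$

Let $p\ge5$. Let $\mathcal D$ consist of the units $d$ modulo $r$ for which $d+2c$ and $d-2c$ are non-zero squares modulo $p$. Then $|\mathcal D|=(\frac14+O(1/p))r$. Put
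$$V'=\bigoplus_{d\in\mathcal D}V(d).$$

The image $T_r$ of $\mathbb T_p$ modulo $r$ is cyclic of order $r(1\pm1/p)$. It acts simply transitively on each circle $w\bar w\equiv d$, for $d\in\mathcal D$. This gives the dimension bound in (5.2). It also shows that $S_Q,S_Q^2,S_Q^3$ fix none of these $V[w]$, so their traces on $V'$ vanish. By (5.4), $\Pi$ is a linear combination of the $\pi(Rz)$. Hence $\|\Pi\|_*^2\le1/R\le Q^{-1/2}$, and (5.2) is proved.

Fix $d\in\mathcal D$. Solving $(x\pm y)^2\equiv d\pm2c$ gives exactly four points of norm $d$ with $xy\equiv c$. Choose one, $w=x+iy$. Then $x$, $y$ and $x^2-y^2$ are units. The support of $f^{(d)}$ consists of the eight points $i^jw$, $i^j\bar w$, and
$$f^{(d)}=\sum_{j=0}^3S_Q^j(f_w+f_{\bar w}).\tag{5.6}$$

*Claim: the vectors $U_tf_w$ span $V(d)$.*

By transitivity, it suffices that their span contains $V[w]$. This is clear if $k$ is even, since then $\dim V[w]=1$.

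Let $k$ be odd, so that $\dim V[w]=p$, $R\mid r^2$ and $Q\mid r^3$. Lift $x,y$ to $\mathbb Z_p$ with $xy=c$. For $n\equiv x\pmod r$,
$$1-rx/n\equiv(1-r)\big(1+r(n-x)/x\big)\pmod Q.$$
Hence
$$\chi_Q(n-rx)=\chi_Q(1-r)\,\psi_Q(ry(n-x))\,\chi_Q(n).$$
This says that $f_w$ is an eigenvector of $\pi(r\bar w)$. Call its eigenvalue $\sigma$.

For $0\le j<p$, choose $t_j\in\mathbb T_p$ with $t_j\equiv1+jri\pmod{r^2}$. Then $U_{t_j}f_w\in V[w]$. By (4.1) and (5.4),
$$\pi(r\bar w)U_{t_j}f_w=U_{t_j}\pi(r\bar w-jr^2i\bar w)f_w=\sigma\,\psi_Q\big(-jr^2(x^2-y^2)\big)U_{t_j}f_w.$$
These $p$ eigenvalues are distinct, which proves the claim.

Let $t_0$ topologically generate $\mathbb T_p$. Every $U_t$ is proportional to a power of $U_{t_0}$. By the claim, $U_{t_0}$ has simple spectrum on $V(d)$, and $\langle f_w,\xi\rangle\ne0$ for every eigenvector $\xi\in V(d)$. The codimension of $W(d)$ in $V(d)^+$ is the number of eigenlines in $V(d)^+$ orthogonal to $f^{(d)}$.

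For a character $\eta$ of $T_r/\langle i\rangle$, let $J_\eta$ act on $V[tw]$ as the scalar $\eta(t)$. It commutes with $S_Q$, and $J_\eta U_{t_0}=\eta(t_0)U_{t_0}J_\eta$. Thus the group of these operators permutes the eigenlines in $V(d)^+$ freely. For an eigenvector $\xi\in V(d)^+$, (5.6) gives
$$\langle f^{(d)},J_\eta\xi\rangle=4\langle f_w,\xi\rangle+4\,\overline{\eta(\bar w/w)}\,\langle f_{\bar w},\xi\rangle.$$
The first term is non-zero. So this expression vanishes for at most a proportion $1/o_d$ of the characters $\eta$, where $o_d$ is the order of $\bar w/w$ in $T_r/\langle i\rangle$. Hence
$$\dim V(d)^+-\dim W(d)\ll\frac{Q}{r\,o_d}.$$

The element $\bar w/w\in T_r$ determines $y/x$, and therefore $d=c(x/y+y/x)$. In a cyclic group, the sum of the reciprocals of the orders of the elements is at most the number of divisors of the group order. Thus $\sum_{d\in\mathcal D}1/o_d\ll r^\varepsilon$. Since $r\ge Q^{1/3}$, we obtain (5.3). This completes the proof of Proposition 5.1. ∎

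## 6. Proof of Theorem 2

Suppose that $\theta(1,\chi)=0$. Write $N=N_0N_1$, where $N_0$ contains the primes below $p_0$ and $N_1$ contains the others.

### Case 1: $N_1\ge N^{1/10}$

For $Q\,\|\,N_0$, let $E_Q$ be the orthogonal projection onto $W_Q$. For $Q\,\|\,N_1$, take $B_Q$ and $E_Q$ from Proposition 5.1(b). Put $E=\bigotimes E_Q$. By (5.1) and Proposition 5.1,
$$Ev=0,\qquad N^{-1}\operatorname{tr}E\gg N^{-\varepsilon}.\tag{6.1}$$

For a vector $\mathbf j=(j_Q)_{Q\|N_1}$ of residues modulo $4$, put
$$B_{\mathbf j}=\bigotimes_{Q\|N_0}E_Q\ \otimes\bigotimes_{Q\|N_1}B_QS_Q^{j_Q}.$$
These operators commute with every $U_t$, and their average is $E$. Write $\mathbf j+l$ for the result of adding $l$ to every coordinate. Then $B_{\mathbf j+l}=B_{\mathbf j}S^l$. Since $Sv=v$, the quantity
$$\mathcal E(\mathbf j)=\langle B_{\mathbf j}v,v\rangle-\frac1N\sum_{l=0}^3\operatorname{tr}B_{\mathbf j+l}$$
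is unchanged by such shifts.

To estimate it, we may therefore assume that
$$N':=\prod_{j_Q=0}Q\ge N_1^{1/4}\ge N^{1/40}.$$
Use Proposition 5.1(b) at the primes dividing $N'$. At every other prime, bound both the norm $\|\cdot\|_*$ and the normalised trace by $1$. This gives
$$\|B_{\mathbf j}\|_*\ll N^\varepsilon(N')^{-1/8},\qquad N^{-1}\operatorname{tr}B_{\mathbf j+l}\ll N^\varepsilon(N')^{-1/4}\quad(l=1,2,3).$$
By Lemma 4.2, $\mathcal E(\mathbf j)\ll N^{2\varepsilon-1/320}$. Averaging over $\mathbf j$ yields
$$\langle Ev,v\rangle=4N^{-1}\operatorname{tr}E+O(N^{2\varepsilon-1/320}).$$
For small $\varepsilon$ and large $N$, this contradicts (6.1).

### Case 2: $N_1<N^{1/10}$

Put $b=p_0!$ and $L=b\,\varphi(N_1)$. Then $8\mid L$, and every prime dividing the order of $\chi$ divides $L$. So every integer $1+jL$ is the square of a unit modulo that order. By Lemma 4.1(b), $\theta(1,\chi^{1+jL})=0$ for all $j$. Orthogonality in $j$ gives, whenever $(l,N)=1$,
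$$\sum_{\substack{n\ge1\\ \chi(n)^L=\chi(l)^L}}n^\kappa\chi(n)e^{-\pi n^2/N}=0.\tag{6.2}$$

Suppose that $\chi(y)^L=1$. The characters $\chi_Q^L$ are trivial for $Q\,\|\,N_1$, and have $p$-power order for $Q=p^k\,\|\,N_0$. Hence $\chi_Q(y^L)=1$ for each $Q$. For $Q\,\|\,N_0$, we have $y^b\in1+2p\mathbb Z_p$, and the primitive character $\chi_Q$ is injective on the image of this group modulo $Q$. Thus $y^L\equiv1\pmod{N_0}$. Lifting the exponent now gives
$$y^b\equiv1\pmod{N_2},\qquad N_2:=\frac{N_0}{\gcd(N_0,\varphi(N_1))}\ge N^{4/5}.\tag{6.3}$$
This congruence has $O(1)$ solutions modulo $N_2$, because $b$ and the prime factors of $N_2$ are bounded.

Let $l$ be a prime in $(\sqrt N/2,\sqrt N]$. It does not divide $N$. In (6.2), the term $n=l$ has modulus at least $e^{-\pi}$, while the terms with $n>\sqrt N\log N$ contribute $o(1)$. So there is a positive integer $n\ne l$, with $n\le\sqrt N\log N$, such that
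$$n\equiv yl\pmod{N_2}$$
for a solution $y$ of (6.3). We have $l\nmid n$. Otherwise $n/l$ would be a solution of (6.3) between $2$ and $2\log N$, which is impossible for large $N$.

If distinct primes $l,l'$ give the same $y$, then $nl'-n'l$ is a non-zero multiple of $N_2$. Hence
$$\Big|\frac nl-\frac{n'}{l'}\Big|\ge\frac{N_2}N\ge N^{-1/5}.$$
All these fractions lie in $(0,2\log N]$. There can therefore be only $O(N^{1/5}\log N)$ primes in $(\sqrt N/2,\sqrt N]$. For large $N$, this contradicts Chebyshev's estimates.

Both cases bound $N$ effectively, which proves Theorem 2. ∎
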